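\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\BB}{\mathbb{B}_{dR}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
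\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theo}{Theorem}
\newtheorem*{theon}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}

\title{Superrigidity for moduli spaces of $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$p$-divisible groups, Rapoport--Zink spaces, period morphisms, superrigidity}

\begin{document}

\begin{abstract}
We determine all analytic morphisms from a basic Rapoport--Zink space of linear or symplectic type and of large enough rank to the Rapoport--Zink space of an arbitrary $p$-divisible group. They all come from direct sums, Cartier duality and isogenies. This is a $p$-adic form of the superrigidity of Hermitian symmetric spaces in which no lattice and no equivariance is assumed. We apply it to the supersingular tubes of Siegel varieties.
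\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Statement of the main theorem}

We work with analytic spaces over a complete algebraically closed field $C|\Qp$, for any prime $p$, and prove the following.

\begin{theon}[Theo.~\ref{theo:main}, Coro.~\ref{coro:main}]
Let $M$ be a connected component, at any finite level, of the generic fibre of the Rapoport--Zink space of a $p$-divisible group $\XX$ over $\Fpb$ of one of two kinds:
\begin{itemize}
\item[(GL)] $\XX=\XX_0^m$, where $\XX_0$ is simple of slope different from $0$ and $1$, and $m\geq 5$, or only $m\geq 3$ if $\XX_0$ has even height;
\item[(Sp)] $\XX$ is supersingular and principally polarized, of dimension $g\geq 3$.
\end{itemize}
Let $S$ be the generic fibre, at any finite level, of the Rapoport--Zink space of an arbitrary $p$-divisible group $\XX'$ over $\Fpb$, or its quotient by a discrete torsion-free group of quasi-isogenies. Then every analytic morphism
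$$f:M\longrightarrow S$$
is modular (Def.~\ref{defi:modular}). In particular, with $H$ and $H'$ the universal deformations:
\begin{enumerate}
\item there are integers $a,b\geq 0$ and a $p$-divisible group $H_0$ over $\OO_C$ such that, for all $x\in M(C)$,
$$H'_{f(x)}\ \text{ is isogenous to }\ H_x^a\times (H_x^D)^b\times H_0;$$
\item $f$ is constant unless $\XX$ or $\XX^D$ is an isogeny factor of $\XX'$.
\end{enumerate}
\end{theon}

Fargues' reduction theory \cite{Fa} is guided by the analogy between $M$ and a Hermitian symmetric space. Over the complex numbers, such a space is a bounded domain and has a great many holomorphic maps to any other one. Rigidity appears in higher rank, but only under an extra hypothesis: equivariance under a lattice (\cite{Mar}, \cite{Mok}), or properness together with a condition on the ranks (\cite{Ts}). The theorem says that \emph{in the $p$-adic case no hypothesis on the map is needed}. Equivariance is part of the conclusion. The analytic space $M$, stripped of its group action and of its period morphism, still determines its universal $p$-divisible group up to isogeny and duality.

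This is not caused by a shortage of functions, since these spaces are expected to be Stein (see \cite{Ya}). Some condition on $\XX$ is necessary, since a Lubin--Tate space is an open polydisc. We do not claim that our bounds on $m$ and $g$ are optimal, and our method does not reach the simple groups $\XX$ of the main theorem of \cite{Fa}.

\subsection*{Description of the different sections}

\subsubsection*{Section \ref{sec:setting}}
We describe the towers by modifications of bundles on the curve, define modular morphisms, and record two facts about pro-\'etale sheaves.

\subsubsection*{Section \ref{sec:SL}}
Hodge--Tate periods turn a tangent vector of $S$ into an endomorphism of the Tate module tensored with $C$. We prove a \emph{Schwarz lemma}: along a disc these endomorphisms have norm at most $1$ (Prop.~\ref{prop:schwarz}). We also prove a \emph{Liouville theorem with coefficients} in an arbitrary $\Zp$-local system on Drinfeld's half-plane (Theo.~\ref{theo:liouville}).

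\subsubsection*{Section \ref{sec:drinfeld}}
The hypothesis on $\XX$ provides many morphisms $\DD\times\Sigma\to M$, where $\DD$ is a disc and $\Sigma$ is a finite covering of the half-plane. The derivative of $f$ along $\DD$ is bounded by the Schwarz lemma, hence flat along $\Sigma$ by the Liouville theorem. This is a differential constraint on the periods of $f$ (Prop.~\ref{prop:key}).

\subsubsection*{Section \ref{sec:rational}}
The constraint spreads by Zariski density, and forces the periods of $f$ to be homogeneous along conics. It follows that \emph{the periods of $f(x)$ are rational functions of the periods of $x$} (Theo.~\ref{theo:rational}). In other words, $f$ respects Hecke orbits.

\subsubsection*{Section \ref{sec:local systems}}
The period domain contains projective lines. We use them to compare the tautological local system with any other $\Qp$-local system on the period domain that acquires a lattice on $M$ (Theo.~\ref{theo:monodromy}).

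\subsubsection*{Section \ref{sec:main}}
A computation with $B_{dR}^+$-lattices finishes the proof. We then give the application to Siegel varieties.

\vspace{.4cm}

The stratifications introduced in \cite{Fa} have since been studied by Shen \cite{Sh} and by Nguyen and Viehmann \cite{NV}, and Siegel domains in period spaces by Mieda \cite{Mi}. Concerning rigidity, the closest earlier results known to us are the computations of the automorphisms of Drinfeld's spaces by Berkovich \cite{Be}, and of their products by Alon \cite{Al}. They concern isomorphisms, and go through the building. Concerning other aspects of the analogy with Hermitian spaces, we mention the Borel extension theorems of \cite{OSZ} and \cite{OP}, and the Ax--Lindemann theorem of Howe and Klevdal \cite{HK}. Several of our ideas have antecedents. Testing a map on product subspaces is classical over the complex numbers (\cite{Mok}, \cite{Ts}). The constancy of bounded functions on the half-plane is classical too; for Drinfeld's coverings compare \cite{CDN}. The endomorphisms of Section~\ref{sec:SL} are the geometric Sen operators of Pan \cite{Pa}, although we do not use that theory. Finally, Scholze and Weinstein used the simple connectedness of projective space to classify the equivariant coverings of Drinfeld's space (\cite{SW}, \S7).

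\section{Towers, periods and modular morphisms}\label{sec:setting}

Let $X$ be the curve attached to $C^\flat$ and $\infty$ its point with residue field $C$ (\cite{FF}). We write $B^+=\widehat{\OO}_{X,\infty}$ and $B=B^+[1/t]$, where $t$ comes from a fixed generator of $\Zp(1)$. We identify $\OO(1)$ with $\OO(\infty)$. The closed unit disc is denoted by $\DD$.

\subsection{Rapoport--Zink towers}

Let $\XX$ be a $p$-divisible group over $\Fpb$ of height $n$ and dimension $d$. Its covariant Dieudonn\'e module gives a bundle $E$ on $X$ of rank $n$ and degree $d$, with slopes in $[0,1]$. This bundle determines $\XX$ up to isogeny. Put
$$\Xi=\widehat{E}_\infty,\qquad N=\Xi/t\Xi.$$
For a subspace $F\subset N$, let $L_F\subset\Xi$ be its inverse image, and let $E_F\subset E$ be the modification at $\infty$ with completion $L_F$. Let $\F$ be the Grassmannian of subspaces of codimension $d$.

We use the following description (\cite{SW}, Theorems B--D; \cite{SW2}, Lecture 24; \cite{Ha}). The locus $\F^a$ where $E_F$ is trivial is open in the Berkovich space of $\F$. It carries a $\Qp$-local system $\VV$, in the sense of \cite{dJ}, with fibres $H^0(X,E_F)$. On the pro-\'etale site there is an isomorphism
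\begin{equation}\label{eq:comp}
\VV\otimes_{\Qp}\BB=\Xi\otimes_{B^+}\BB
\end{equation}
which identifies $\VV\otimes\BB^+$ with the family of lattices $L_F$. Let $\M_\infty$ be the $\GL_n(\Qp)$-torsor of bases of $\VV$. Its points are the modifications $x:\OO^n\hookrightarrow E$ at $\infty$ with cokernel killed by $t$. The quotients $\M_K=\M_\infty/K$ by compact open subgroups form the Rapoport--Zink tower of \cite{RZ}. The covering $\pi:\M_K\to\F^a$ is the period morphism, and $\pi^*\VV$ is the rational Tate module of the universal deformation.

\subsection{The source}

From now on we are in one of the following cases.
\begin{itemize}
\item[(GL)] $E=\OO(d_0/h_0)^m$ with $0<d_0<h_0$ coprime, and either $m\geq5$, or $m\geq 3$ and $h_0$ is even. We put $G=\SL_n$ and $\JJ=\GL(N)$.
\item[(Sp)] $E=\OO(1/2)^g$ with $g\geq 3$, equipped with the sum of the determinant pairings, an alternating form with values in $\OO(1)$. We replace $\F$ by the Lagrangian Grassmannian, and put $G=\Sp_{2g}$ and $\JJ=\Sp(N)$.
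\end{itemize}
In case (GL), we trivialize $\det E_F=(\det E)(-d\infty)$, which does not depend on $F$. In case (Sp), the form restricts to a perfect $\OO$-valued form on $E_F$. In both cases $\VV$ and $\Xi\otimes B$ get $G$-structures which correspond under (\ref{eq:comp}). Let $M_\infty\to\F^a$ be the resulting $G(\Qp)$-torsor, and put $M_K=M_\infty/K$ for $K\subset G(\Qp)$ compact open.

By the theorem of Chen and Gleason (\cite{Ch}; \cite{Gl}, Theorem 1), \emph{the spaces $M_K$ are connected, and they are the connected components of the corresponding Rapoport--Zink tower}. In particular $\F^a$ is connected.

Let $J$ be the group of automorphisms of $E$, preserving the form in case (Sp). Since $E$ is semistable, $J$ is the group of $\Qp$-points of a $\Qp$-form of $\JJ$. Hence \emph{an analytic function near $1\in\JJ$ which vanishes on $J$ is zero}. We put $\jj=\Lie\JJ$.

\subsection{The target}

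Let $\XX'$ be any $p$-divisible group over $\Fpb$, and denote the associated objects by $n'$, $E'$, $\Xi'$, $N'$, $\F'$, $\VV'$, $\M'_{K'}$, $\pi'$. The group $J'$ of self-quasi-isogenies of $\XX'$ acts properly on $\M'_{K'}$ (cf.\ \cite{RZ}, Chap.~2). Let $\Gamma'\subset J'$ be a discrete torsion-free subgroup, possibly trivial, and
$$S=\Gamma'\backslash\M'_{K'}.$$
The projection $\M'_{K'}\to S$ is a topological covering of Berkovich spaces. We fix a lattice of $\Qp^{n'}$ stable under $K'$. It defines a morphism from $\M'_{K'}$ to the generic fibre of the formal scheme of Rapoport and Zink. It also defines a $\Zp$-local system $\TT$ on $S$, the Tate module.

Put $E^D=E^\vee(\infty)$. The inverse transpose of $x:\OO^n\hookrightarrow E$ is a modification $x^D:\OO^n\hookrightarrow E^D$, which corresponds to the Cartier dual.

\begin{defi}\label{defi:modular}
A morphism $M_K\to S$ is modular if it is induced by a morphism
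$$\sigma:M_\infty\longrightarrow\M'_\infty,\qquad x\longmapsto\iota\circ\big(x^{\oplus a}\oplus (x^D)^{\oplus b}\oplus x_0\big)\circ\gamma.$$
Here $x_0:\OO^c\hookrightarrow E_0$ is a fixed modification at $\infty$ with cokernel killed by $t$, the map $\iota:E^a\oplus(E^D)^b\oplus E_0\to E'$ is an isomorphism, and $\gamma\in\GL_{n'}(\Qp)$.
\end{defi}

Every such $\sigma$ induces a morphism $M_K\to \M'_{K'}$ once $K$ is small enough. It lies over an algebraic morphism $\F\to\F'$, of the form $F\mapsto\iota(F^a\oplus (F^\perp)^b\oplus F_0)$.

\subsection{Two lemmas on pro-\'etale sheaves}

Let $W$ be a connected smooth affinoid, and let $\widetilde W$ be the limit of its pointed connected finite \'etale coverings, with Galois group $\Delta$. It is affinoid perfectoid (\cite{SW2}, Lemma 10.1.6). Thus every element of $\Oh(\widetilde W)$ is a uniform limit of analytic functions on finite coverings of $W$ (\cite{Sc}, Lemma 4.10). In particular, its supremum norm is computed on $C$-points.

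\begin{lemm}\label{lemm:ax}
There is a constant $c_W$ such that every $u\in\Oh(\widetilde W)$ satisfies
$$\mathrm{dist}(u,\OO(W))\leq c_W\sup_{\delta\in\Delta}\|\delta u-u\|.$$
\end{lemm}

\begin{proof}
We have $H^i_{cont}(\Delta,\Oh(\widetilde W))=H^i(W_{\text{pro\'et}},\Oh)\simeq\Omega^i(W)$ by \cite{Sc2}, Prop.~3.23. So the coboundary from $\Oh(\widetilde W)$ to continuous $1$-cocycles is a morphism of Banach $\OO(W)$-modules with kernel $\OO(W)$ and finitely generated cokernel. Submodules of finite $\OO(W)$-modules are closed. The open mapping theorem then shows that the coboundary has closed image, and therefore that it is strict.
\end{proof}

\begin{lemm}\label{lemm:constant}
A section of $\BB$ on a smooth analytic space is equal to an element of $B$ on a small polydisc around any given $C$-point.
\end{lemm}

\begin{proof}
A small polydisc around the point is contained in an affinoid domain isomorphic to $\{|T_1|=\dots=|T_k|=1\}$. Consider the covering obtained by extracting $p$-power roots of the $T_i$. On it, a section of $\BB^+$ has a unique expansion $\sum b_\alpha[T^\flat]^\alpha$, with $\alpha\in\Z[1/p]^k$ and $b_\alpha\in B^+$, convergent modulo each power of $t$. Galois invariance means that $([\varepsilon]^{\alpha_i}-1)b_\alpha=0$ for all $i$ and $\alpha$, where $\varepsilon$ generates $\Zp(1)$. As $B^+$ is a domain, $b_\alpha=0$ for $\alpha\neq0$.
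\end{proof}

\section{A Schwarz lemma and a Liouville theorem}\label{sec:SL}

\subsection{The Schwarz lemma}

Consider a $C$-point of $\M'_{K'}$, with $p$-divisible group $H$, Tate module $T$ and period $F\subset N'$. We have $T\otimes C=L_F/tL_F$, whence two maps
$$\alpha:T\otimes C\longrightarrow L_F/t\Xi'=F,\qquad \beta:N'/F=\Xi'/L_F\xrightarrow{\ t\ }T\otimes C.$$
They form the Hodge--Tate sequence of $H$ (\cite{SW}, Prop.~5.1.6). So, up to sign, they come from $\alpha_H:T\to\omega_{H^D}$ and from the transpose $\Lie H\to T\otimes\OO_C$ of $\alpha_{H^D}$. For a tangent vector $v\in\Hom(F,N'/F)$, we put
$$\theta(v)=\beta\circ v\circ\alpha\in\End(T)\otimes C.$$
This construction works in families and is $J'$-equivariant. It defines a morphism $\theta:T_S\otimes\Oh\to\End(\TT)\otimes\Oh$. We give the target the norm with unit ball $\End(\TT)\otimes\Oh^+$.

\begin{prop}\label{prop:schwarz}
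For every morphism $h:\DD\to S$, the section $\theta(\partial h/\partial s)$ has norm $\leq1$ everywhere. Here $s$ is the coordinate on $\DD$.
\end{prop}

\begin{proof}
The Berkovich disc is simply connected, so we may replace $S$ by the generic fibre of the formal scheme of Rapoport and Zink. Choose a formal affine open $\mathrm{Spf}\,A$ whose generic fibre contains the image of the Gauss point. In the adic space $\DD$, every open neighbourhood of the Gauss point contains the generic fibre of a dense open $\mathfrak U\subset\mathrm{Spf}\,\OO_C\langle s\rangle$. For a suitable $\mathfrak U$, the restriction of $h$ thus comes from a morphism $\mathfrak U\to\mathrm{Spf}\,A$.

By Grothendieck--Messing theory, $d\pi'$ identifies the tangent bundle of the formal scheme with $\Hom(\omega_{H^D},\Lie H)$ (\cite{RZ}, Chap.~5). As $\alpha$ and $\beta$ are integral, the bound holds at the points of $\mathfrak U_\eta(C)$.

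It remains to apply the maximum principle. Each matrix coefficient of our section is a function on $\widetilde\DD$. It is at distance $\leq1$ from an analytic function $u$ on a finite covering of $\DD$. The coefficients of the characteristic polynomial of $u$ are bounded by $1$ on $\mathfrak U_\eta(C)$, hence on $\DD$. So $|u|\leq1$ everywhere.
\end{proof}

\subsection{The Liouville theorem}

Let $\Q_q|\Qp$ be a finite unramified extension, and put $\Omega=\PP^1_C\smallsetminus\PP^1(\Q_q)$.

\begin{theo}\label{theo:liouville}
Let $\Sigma\to\Omega$ be a finite \'etale covering and $\LL$ a $\Zp$-local system on $\Sigma$. Every bounded section of $\LL\otimes\Oh$ belongs to $H^0(\Sigma,\LL)\otimes_{\Zp}C$.
\end{theo}

\begin{proof}
By taking direct images we reduce to $\Sigma=\Omega$. Let $\widetilde\Omega\to\Omega$ be the connected profinite \'etale Galois covering cut out by $\LL$, with group $\Delta$. It suffices to prove that each coordinate $u$ of the section is constant on $\widetilde\Omega$. After subtracting a constant, $u$ vanishes at a $C$-point $y_0$. Suppose that $R=\sup|u|$ is positive.

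Let $\Omega_i$ be the complement in $\PP^1$ of the open discs of spherical radius $|p|^i$ centred at the points of $\PP^1(\Q_q)$. The Mittag-Leffler decomposition gives
\begin{equation}\label{eq:ML}
|w(z)-w(z')|\leq|p|\,\|w\|\qquad\text{for } w\in\OO(\Omega_2)\text{ and } z,z'\in\Omega_1(C).
\end{equation}
Choose $0<\epsilon\leq|p|$ with $\epsilon\,c_{\Omega_2}<|p|$. The group $\Delta$ acts on the coordinates of the section, which are bounded, through a continuous matrix representation. So there is an open normal subgroup $\Delta_1$, of index $k$ say, with $\|\delta u-u\|\leq\epsilon R$ for all $\delta\in\Delta_1$. Take coset representatives $\delta_1=1,\dots,\delta_k$ and write
$$P(T)=\prod_{i=1}^k(T-\delta_iu)=\sum_{i=0}^k a_iT^{k-i}.$$
Then $\|a_i\|\leq R^i$, and $\|\delta a_i-a_i\|\leq\epsilon R^i$ for \emph{all} $\delta\in\Delta$.

Apply Lemma~\ref{lemm:ax} over any $\GL_2(\Q_q)$-translate of $\Omega_2$. There, $a_i$ is within $|p|R^i$ of an analytic function of norm $\leq R^i$. By (\ref{eq:ML}), the values of $a_i$ above the corresponding translate of $\Omega_1$ differ by at most $|p|R^i$. These translates cover $\Omega$, and any two of them are joined by a chain of overlapping ones. The ultrametric inequality now gives $|a_i-a_i(y_0)|\leq|p|R^i$ on the whole of $\widetilde\Omega$.

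Let $P_0\in C[T]$ be the value of $P$ at $y_0$. Since $P(u)=0$, we get $|P_0(u)|\leq|p|R^k$. Fix $\lambda$ with $|p|^{1/k}<\lambda<1$. The open sets $\{|u-\xi|<\lambda R\}$, for $\xi$ a root of $P_0$, then cover the Berkovich space of $\widetilde\Omega$. They are stable under $\Delta_1$, and any two are equal or disjoint. As $\widetilde\Omega/\Delta_1$ is connected, the set attached to the root $\xi=0$ is the whole space. Hence $R\leq\lambda R$, a contradiction.
\end{proof}

\section{Drinfeld curves in the period domain}\label{sec:drinfeld}

\subsection{Construction}

This is where the bounds on $m$ and $g$ come from. Objects attached to a bundle $E_i$ carry the index $i$.

\begin{prop}\label{prop:curve}
There are a decomposition $E=E_1\oplus E_2$ with $E_1\neq0$, orthogonal in case {\rm(Sp)}, a field $\Q_q$, and a morphism $\kappa_2:\PP^1\to\F_2$ with the following properties.
\begin{enumerate}
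\item There are subspaces $P\subset Q\subset N_2$ and an isomorphism $Q/P\simeq C^2\otimes C^2$ such that $\kappa_2(z)/P=\ell_z\otimes C^2$, where $\ell_z\subset C^2$ is the line defined by $z$. In case {\rm(Sp)}, $P=0$, $Q=N_2$, and the action of $\SL_2$ on the first factor is symplectic.
\item We have $\kappa_2(\Omega)\subset\F_2^a$, and the local system $\kappa_2^*\VV_2$ on $\Omega$ contains a lattice.
\end{enumerate}
\end{prop}

\begin{proof}
In case (GL), put $(e,\nu)=(h_0/2,\,d_0-1)$ if $h_0$ is even, and $(e,\nu)=(h_0,\,2d_0-1)$ if $h_0$ is odd. In case (Sp), put $(e,\nu)=(1,0)$. In all cases $0\leq\nu\leq2e-2$. Let $q=p^e$, and let $X_{2e}\to X_e\to X$ be the coverings given by unramified extension of scalars. Recall that direct images of line bundles along these coverings are semistable (\cite{FF}, Chap.~8).

Fix a point $\infty_0\in X_e$ above $\infty$. There are $2e-2$ points of $X_{2e}$ above $\infty$ and not above $\infty_0$. Let $Z$ be the sum of $\nu$ of them, and let $\G_0\subset\G$ be the direct images on $X_e$ of $\OO(1)\subset\OO(1)(Z)$. Then $\G_0=\OO_{X_e}(1/2)$. Define $E_2$ as the direct image on $X$ of $\G^2$. It is semistable of rank $4e$ and degree $2(\nu+1)$. In case (GL) it is therefore $\OO(d_0/h_0)^2$ or $\OO(d_0/h_0)^4$, a proper direct summand of $E$.

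In case (Sp), $E_2=\Qp^2\otimes\OO(1/2)$. Twisting the determinant pairing of $\OO(1/2)$ by a nonzero endomorphism of reduced trace zero gives a perfect symmetric form. We tensor it with the determinant pairing of $\Qp^2$. Perfect alternating $\OO(1)$-valued forms on powers of $\OO(1/2)$ correspond to Hermitian forms over the quaternion division algebra, and these are classified by their rank. So $E_2$ is a proper orthogonal summand of $E$.

Let $\mathcal E_z\subset\OO_{X_e}^2$ be the sheaf of sections whose value at $\infty_0$ lies in $\ell_z$. The direct image of $\mathcal E_z\otimes\G_0\subset\G^2$ is a modification of $E_2$ at $\infty$, with cokernel of length $2+2\nu$ killed by $t$. This defines $\kappa_2(z)$, and (1) holds by construction.

At a geometric point $z$ of $\Omega$, the bundle $\mathcal E_z$ has degree $-1$ and no nonzero section. It is thus isomorphic to $\OO_{X_e}(-1/2)$, and $\mathcal E_z\otimes\G_0$ is trivial. The isomorphisms $\OO_{X_e}(-1/2)\simeq\mathcal E_z$ form a pro-\'etale $D^\times$-torsor on $\Omega$, where $D$ is the quaternion division algebra over $\Q_q$ (\cite{FS}, Theorem III.4.5). The local system $\kappa_2^*\VV_2$ is associated with this torsor. Since $\det\mathcal E_z=\OO(-\infty_0)$ is constant, the torsor reduces to the group of elements of reduced norm $1$. This group is compact, which proves (2).
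\end{proof}

\subsection{The key result}\label{sec:key}

For the rest of the paper we fix $M=M_K$ and a morphism $f:M\to S$. Choose $F_1\in\F_1^a(C)$ and $z_0\in\Omega(C)$, and put
$$\kappa(z)=F_1\oplus\kappa_2(z),\qquad o=\kappa(z_0),\qquad\jj_i=\jj\cap\End(N_i).$$
On a small polydisc around $o$, choose a section of $\pi:M\to\F^a$, and a lift to $\M'_{K'}$ of its composite with $f$. Composing with $\pi'$ gives a morphism $\Phi$ from this polydisc to $\F'$. We may assume that its image lies in a standard affine chart.

An element $Y\in\jj$ defines a vector field $F\mapsto Y(F)$ on $\F$, and likewise an element of $\End(N')$ defines a vector field on $\F'$. Let $\U$ be a polydisc around $1$ in $\JJ$ such that $\U\cdot o$ lies in the domain of $\Phi$.

\begin{defi}
For $g\in\U(C)$, let $\fl_g$ be the space of those $Y\in\jj$ for which there is $A\in\End(N')$ such that, for all $z$ near $z_0$,
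\begin{equation}\label{eq:lift}
d(\Phi\circ g)\big(Y(\kappa(z))\big)=A\big(\Phi(g\kappa(z))\big).
\end{equation}
\end{defi}

The point is that $A$ does not depend on $z$.

\begin{prop}\label{prop:key}
For $j\in J\cap\U$ we have $\jj_1\subset\fl_j$.
\end{prop}

\begin{proof}
Let $Y\in\jj_1$. For $k$ large there is a morphism
$$\DD\times\Omega\longrightarrow\F^a,\qquad(s,z)\longmapsto j\big(\exp(p^ksY)F_1\oplus\kappa_2(z)\big).$$
The inverse image of $\VV$ is the direct sum of a local system coming from $\DD$ and of $\kappa_2^*\VV_2$. Both contain lattices when $k$ is large. We can trivialize these lattices modulo any given power of $p$, by increasing $k$ and by passing to a connected finite \'etale covering $(\Sigma,y_0)\to(\Omega,z_0)$. The monodromy then fixes the chosen point of $M$ above $jo$. We obtain a lift $\psi:\DD\times\Sigma\to M$ which sends $(0,y_0)$ to that point.

Let $v_y$ be the derivative of $f\circ\psi$ with respect to $s$ at $(0,y)$, and let $\TT_\Sigma$ be the inverse image of $\TT$ on $\{0\}\times\Sigma$. Apply Proposition~\ref{prop:schwarz} to each disc $\DD\times\{y\}$. It shows that $\theta(v)$ is a bounded section of $\End(\TT_\Sigma)\otimes\Oh$. By Theorem~\ref{theo:liouville},
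$$\theta(v)\in H^0(\Sigma,\End(\TT_\Sigma))\otimes C.$$
Lift it to $\eta\in H^0(\Sigma,\End(\TT_\Sigma))\otimes B^+$. By (\ref{eq:comp}) and Lemma~\ref{lemm:constant}, on a small disc around $y_0$ the section $\eta$ is a \emph{constant} endomorphism of $\Xi'\otimes B$.

For a $C$-point $y$ of this disc, let $F_y\subset N'$ and $L_y\subset\Xi'$ be the corresponding subspace and lattice. Then $\eta$ preserves $L_y$ and induces $\theta(v_y)$ on $L_y/tL_y$. By the definition of $\theta$, this means that
$$t^{-1}\eta(L_y)\subset\Xi',\qquad t^{-1}\eta(t\Xi')\subset L_y,$$
and that $v_y:L_y/t\Xi'\to\Xi'/L_y$ is induced by $t^{-1}\eta$. As this holds for all $y$, the map $t^{-1}\eta$ induces a single linear map
$$\textstyle\sum_yF_y\longrightarrow N'/\bigcap_yF_y$$
which gives rise to every $v_y$. Choose $A\in\End(N')$ inducing it. Then $p^{-k}A$ satisfies (\ref{eq:lift}).
\end{proof}

\section{Rationality of the periods}\label{sec:rational}

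\subsection{Homogeneity along conics}

Proposition~\ref{prop:key} concerns directions transverse to $\kappa$. We now pass to the tangent directions. This is possible because the curve $\kappa$ does not determine the decomposition $N=N_1\oplus N_2$ over $C$.

\begin{prop}\label{prop:tangent}
There is a nonempty Zariski open $\U^\circ\subset\U$ such that $\jj_2\subset\fl_g$ for all $g\in\U^\circ(C)$.
\end{prop}

\begin{proof}
Expand both sides of (\ref{eq:lift}) in powers of $z-z_0$. We get a linear system $b_g(Y)=a_g(A)$, with countably many equations, whose coefficients are analytic functions of $g\in\U$. Let $k$ be the maximal rank of $a_g$, and let $\U^\circ$ be the locus where it is attained. For $Y\in\jj_1$, the minors of size $k+1$ of the augmented matrix $(a_g\,|\,b_g(Y))$ vanish on $J\cap\U$ by Proposition~\ref{prop:key}. Hence they vanish on $\U$. It follows that $\jj_1\subset\fl_g$ for all $g\in\U^\circ(C)$.

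Fix such a $g$. If $h\in\JJ(C)$ is close to $1$ and fixes $\kappa$ pointwise, then $a_{gh}=a_g$ and $\fl_g=\Ad(h)\fl_{gh}$. So $gh\in\U^\circ$ and $\Ad(h)\jj_1\subset\fl_g$. Let $\mathfrak q\subset\jj$ be the subalgebra preserving all the subspaces $\kappa(z)$. Take $h=\exp(s_1Y_1)\exp(s_2Y_2)$ with $Y_1,Y_2\in\mathfrak q$, and differentiate. We find
$$\jj_1+[\mathfrak q,[\mathfrak q,\jj_1]]\subset\fl_g.$$
It remains to see that the left side contains $\jj_2$. Note that $0\neq F_1\neq N_1$.

In case (GL), choose $w\in F_1\smallsetminus\{0\}$ and $u\in N_1\smallsetminus F_1$. Choose linear forms $\lambda,\mu$ vanishing on $N_2$, with $\lambda(w)=\mu(u)=1$ and $\mu(F_1)=0$. Let $v\in N_2$, and let $\xi$ be a linear form vanishing on $N_1$. Then $v\otimes\mu$ and $w\otimes\xi$ lie in $\mathfrak q$, while $u\otimes\lambda$ and $w\otimes\lambda$ lie in $\jj_1$. We have
$$\big[[v\otimes\mu,\,u\otimes\lambda],\,w\otimes\xi\big]=[v\otimes\lambda,\,w\otimes\xi]=v\otimes\xi-\xi(v)\,w\otimes\lambda,$$
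and the elements $v\otimes\xi$ span $\jj_2$.

In case (Sp), identify $\jj$ with $\mathrm{Sym}^2N$. Choose $w\in F_1$ and $u\in N_1$ with $\langle w,u\rangle=1$. For $v\in N_2$, the map $Y=\langle w,\cdot\rangle v+\langle v,\cdot\rangle w$ lies in $\mathfrak q$, and $Yu=v$, $Yv=0$. So $[Y,[Y,u^2]]=2v^2$, and the elements $v^2$ span $\jj_2$.
\end{proof}

Split the flag $P\subset Q\subset N_2$ of Proposition~\ref{prop:curve}. This gives a subalgebra $\mathfrak{sl}_2\subset\jj_2$ tangent to $\kappa$, which acts on it as on $\PP^1$. Let $R\in\mathfrak{sl}_2$ be a nilpotent element which does not preserve $\ell_{z_0}$.

\begin{coro}\label{coro:conic}
For $g\in\U^\circ(C)$, the affine coordinates of $\Phi(g\exp(\tau R)o)$ are rational functions of $\tau$ of degree $\leq n'^2$.
\end{coro}

\begin{proof}
The pairs $(Y,A)\in\mathfrak{sl}_2\times\End(N')$ satisfying (\ref{eq:lift}) form a Lie algebra, because brackets of related vector fields are related. By Proposition~\ref{prop:tangent} it maps onto $\mathfrak{sl}_2$, and by Levi's theorem this surjection has a section. So it contains a pair $(R,A)$ with $A$ nilpotent. Integrating gives $\Phi(g\exp(\tau R)o)=\exp(\tau A)\Phi(go)$. The Pl\"ucker coordinates of the right side are polynomials of degree $\leq n'^2$.
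\end{proof}

\subsection{The rationality theorem}

Let $\widetilde M$ be a connected component of $M\times_S\M'_{K'}$ through which the local lift of Section~\ref{sec:key} factors. Let $\tilde f:\widetilde M\to\M'_{K'}$ be the projection. When $\Gamma'$ is trivial, $\widetilde M=M$. We still write $\pi$ for the map $\widetilde M\to\F^a$.

\begin{theo}\label{theo:rational}
There is a morphism $\Psi:\F^a\to\F'^a$, given by a rational map from $\F$ to $\F'$, such that $\pi'\circ\tilde f=\Psi\circ\pi$.
\end{theo}

\begin{proof}
Choose a complement $o'$ of $o$ in $N$, Lagrangian in case (Sp), such that $R(N)\subset o'\subset\ker R$. Then $R$ belongs to the abelian subalgebra $\mathfrak u=\jj\cap\Hom(N/o',o')$, and $Z\mapsto\exp(Z)o$ is an affine chart of $\F$. The common stabilizer of $o$ and $o'$ is connected and acts irreducibly on $\mathfrak u$. It therefore contains elements $h_i$, as close to $1$ as we wish, such that the $R_i=\Ad(h_i)R$ form a basis of $\mathfrak u$.

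Fix $g_0\in\U^\circ(C)$. For $Z$ small, $g=g_0\exp(Z)h_i$ lies in $\U^\circ$, and
$$g\exp(\tau R)o=g_0\exp(Z+\tau R_i)o.$$
By Corollary~\ref{coro:conic} and Lemma~\ref{lemm:hurwitz} below, $\Phi$ coincides near $g_0o$ with a rational map $\Psi$. Since $\widetilde M$ is smooth and connected, $\pi'\circ\tilde f=\Psi\circ\pi$ wherever the right side is defined. The two morphisms $\widetilde M\times_{\F}\widetilde M\to\F'$ induced by $\pi'\circ\tilde f$ thus agree on a dense Zariski open subset, hence everywhere. So $\pi'\circ\tilde f$ descends along the \'etale surjection $\pi$.
\end{proof}

The next lemma is a form of Hurwitz's theorem on separately rational functions.

\begin{lemm}\label{lemm:hurwitz}
Let $u$ be an analytic function on a polydisc. Suppose that its restriction to each line parallel to a coordinate axis is rational of degree $\leq k$. Then $u$ is rational.
\end{lemm}

\begin{proof}
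We use induction on the number of variables, which we write $(z_1,z')$. For each value of $z'$, the functions $z_1^i$ and $z_1^iu$, for $0\leq i\leq k$, are linearly dependent as functions of $z_1$. Let $u_0,\dots,u_l$ be a minimal subfamily with this property. By minimality there are constants $c_1,\dots,c_l$ such that $\det(u_i(c_j,z'))_{1\leq i,j\leq l}$ is not identically zero. Put $c_0=z_1$. Then $\det(u_i(c_j,z'))_{0\leq i,j\leq l}=0$. Expanding this determinant gives a nontrivial linear relation between the $u_i$, whose coefficients are rational in $z'$ by induction. The powers of $z_1$ are independent, so the relation can be solved for $u$.
\end{proof}

\section{Local systems on the period domain}\label{sec:local systems}

\subsection{Projective lines}

The next lemma rests on the argument which shows that the period morphism of Gross and Hopkins \cite{HG} is surjective.

\begin{lemm}\label{lemm:lines}
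There is a point $F\in\F^a(C)$ at which the tangent space of $\F$ is spanned by the tangents of projective lines contained in $\F^a$.
\end{lemm}

\begin{proof}
First note that a modification of colength $1$ of $\OO(1/k)$ is trivial. Indeed it has degree $0$, and its subbundles of smaller rank have slope $<1/k$, hence degree $\leq0$.

In case (Sp), write $E=\OO(1/2)\otimes\Qp^g$ and take $F=\ell\otimes C^g$ for some line $\ell$. For each anisotropic vector $v\in\Qp^g$, the line $\ell'\mapsto(\ell'\otimes v)\oplus(\ell\otimes v^\perp)$ is contained in $\F^a$. Its tangent at $F$ is spanned by $v^2\in\mathrm{Sym}^2C^g$. These vectors span the tangent space.

In case (GL), take any $F\in\F^a(C)$ and put $V=H^0(X,E_F)$. Embed $N/F$ in $V\otimes C$ by multiplication by $t$. For $0\neq w\in N/F$, let $Q\subset N$ be the inverse image of $Cw$. The bundle $E_Q$ has degree $1$ and slopes $\geq0$, and $\Hom(E_Q,\OO)$ is the space of forms in $V^\vee$ which kill $w$. Call $w$ good if this space is zero. In that case $E_Q\simeq\OO(1/n)$, so the projective space of hyperplanes of $Q$ is contained in $\F^a$. Its tangent space at $F$ is $\Hom(F,Cw)$.

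It suffices to show that good vectors span $N/F$. They form an open set, because $\PP(V^\vee)$ is compact, so we only need to find one. Let $(w_i)$ be a basis of $N/F$. Since $\Hom(E,\OO)=0$, no nonzero form in $V^\vee$ kills all the $w_i$. The values of these forms on the $w_i$ lie in a finite-dimensional $\Qp$-subspace $\Lambda\subset C$. The valuations of the nonzero elements of $\Lambda$ fall into finitely many classes modulo $\Z$. We can therefore choose $c_i\in C^\times$ such that the sum $\sum c_i\Lambda$ is direct. Then $\sum c_iw_i$ is good.
\end{proof}

\begin{prop}\label{prop:split}
There is a polydisc $U\subset\F^a$, of dimension $\dim\F$, over which every finite \'etale covering of $\F^a$ is trivial.
\end{prop}

\begin{proof}
Take $F$ as in Lemma~\ref{lemm:lines}. Consider the morphisms $\psi:(W,0)\to(\F^a,F)$, with $W$ a polydisc, which trivialize all finite \'etale coverings of $\F^a$. The constant morphism is one of them. Choose one for which the rank of $d\psi_0$ is maximal.

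Suppose that $d\psi_0$ is not surjective. Choose a line $\ell:\PP^1\to\F^a$ with $\ell(0)=F$ whose tangent is not in the image. After shrinking $W$, we have $\psi(s)=g(s)F$ for a morphism $g:W\to\JJ$ with $g(0)=1$. Since $\F^a$ is open and $\PP^1$ is proper, we may also assume that $(s,\tau)\mapsto g(s)\ell(\tau)$ maps $W\times\PP^1$ to $\F^a$. By relative GAGA \cite{Ko} and the simple connectedness of $\PP^1$, every finite \'etale covering of $W\times\PP^1$ comes from $W$. Those coming from $\F^a$ are trivial on $W\times\{0\}$, hence trivial. Restricting to $W\times\DD$ contradicts the maximality of the rank.

So $d\psi_0$ is surjective, and $\psi$ has a section over a small polydisc $U$ around $F$.
\end{proof}

\subsection{Monodromy}

For an algebraic representation $r$ of $G$ over $\Qp$, let $r(\VV)$ be the local system on $\F^a$ associated with $r$ and the torsor $M_\infty$.

\begin{theo}\label{theo:monodromy}
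Let $\WW$ be a $\Qp$-local system on $\F^a$ whose inverse image on $M_K$ contains a lattice. Then there is an algebraic representation $r$ of $G$ such that $\WW_{|U}\simeq r(\VV)_{|U}$.
\end{theo}

\begin{proof}
Let $\Pi$ be de Jong's fundamental group of $\F^a$, at a base point in $U$. Connected coverings give transitive $\Pi$-sets, finite $\Pi$-sets are finite \'etale coverings, and $\Qp$-local systems are continuous representations (\cite{dJ}, Theorems 2.10 and 4.2). Let $\rho:\Pi\to G(\Qp)$ and $\rho':\Pi\to\GL_k(\Qp)$ be the monodromies of $\VV$ and $\WW$. The image of $\rho$ is dense, because $M_\infty$ is connected at every finite level.

Let $\HH$ be the closure of the image of $(\rho,\rho')$. It is a $p$-adic Lie group. By hypothesis $\rho'(\rho^{-1}(K))$ is bounded, so the inverse image of $K$ in $\HH$ is compact. Hence $\HH\to G(\Qp)$ is surjective, with compact kernel $\Delta$.

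The group $\Delta$ is topologically finitely generated, so its group of outer automorphisms is profinite. Now $G(\Qp)$ is generated by unipotent elements, so it has no proper normal subgroup which is open or of finite index. Its outer action on $\Delta$ is therefore trivial. This means that the centralizer $Z$ of $\Delta$ in $\HH$ maps onto $G(\Qp)$. Thus $\Lie Z$ is a central extension of $\Lie G$. Its derived algebra $\mathfrak s$ is stable under $\HH$ and maps isomorphically to $\Lie G$. As $G$ is simply connected, $\mathfrak s$ is the graph of $dr$ for an algebraic representation $r:G\to\GL_k$.

For $(g,g')\in\HH$, put $u(g,g')=r(g)^{-1}g'$. Since $\mathfrak s$ is stable under $\HH$, this element commutes with $r(G)$. So $u$ is a continuous homomorphism, and its derivative vanishes on $\mathfrak s$. The image of $\ker u$ in $G(\Qp)$ is then open and normal, hence equal to $G(\Qp)$. It follows that $u(\HH)=u(\Delta)$ is profinite. By Proposition~\ref{prop:split}, $u$ is trivial on the fundamental group of $U$. There we have $\rho'=r\circ\rho$.
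\end{proof}

\section{The superrigidity theorem}\label{sec:main}

Let $\Psi$ be as in Theorem~\ref{theo:rational}, and put $\WW=\Psi^*\VV'$, with monodromy $\rho'$.

\subsection{Removing the discrete group}

\begin{prop}\label{prop:lifting}
The morphism $f$ lifts to $\M'_{K'}$.
\end{prop}

\begin{proof}
Let $\Gamma\subset\Gamma'$ be the Galois group of $\widetilde M\to M$. We show that it is trivial. By Theorem~\ref{theo:rational}, $\Gamma$ fixes all the subspaces $\Psi(F)$. So the $\Qp$-algebra $\mathcal A\subset\End(\XX')\otimes\Q$ generated by $\Gamma$ acts faithfully on $\WW$. The monodromy of $f^*\TT\otimes\Q$ is the product of $\rho'$ and of a surjection $\delta:\pi_1(M)\to\Gamma$, and it is bounded. Since $\rho'$ commutes with $\mathcal A$, the action of $\Gamma$ on $\mathcal A$ by conjugation is bounded.

Take $\gamma\in\Gamma$, and let $\lambda$ be the absolute value of one of its eigenvalues. Let $\epsilon\in\Qp[\gamma]$ be the idempotent which cuts out the eigenvalues of absolute value $\lambda$. Conjugation by the powers of $\gamma$ is bounded, so $\epsilon\mathcal A(1-\epsilon)=(1-\epsilon)\mathcal A\epsilon=0$. Thus $\epsilon$ is central in $\mathcal A$.

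The local system $\det(\epsilon\WW)$ is constant, because $\det(\epsilon E'_{\Psi(F)})$ is the twist of $\det(\epsilon E')$ by a fixed multiple of $\infty$. Hence the determinant of $\delta$ on $\epsilon\WW$ is bounded, which forces $\lambda=1$. All the eigenvalues of $\gamma$ are therefore units, and $\gamma^{\Z}$ is relatively compact in $J'$. As $\Gamma'$ is discrete and torsion-free, $\gamma=1$.
\end{proof}

\subsection{End of the proof}

\begin{theo}\label{theo:main}
In cases {\rm(GL)} and {\rm(Sp)}, every morphism $f:M_K\to S$ is modular.
\end{theo}

\begin{proof}
By Proposition~\ref{prop:lifting} we may assume that $S=\M'_{K'}$. Then $\pi^*\WW$ contains the lattice $f^*\TT$, so Theorem~\ref{theo:monodromy} gives an isomorphism $\WW_{|U}\simeq r(\VV)_{|U}$. Tensor it with $\BB$. By (\ref{eq:comp}) and Lemma~\ref{lemm:constant}, after shrinking $U$ it comes from a constant identification $\Xi'\otimes B=r(\Xi\otimes B)$. Under this identification $L_{\Psi(F)}=r(L_F)$. Hence
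\begin{equation}\label{eq:sandwich}
t\Xi'\subset r(L_F)\subset\Xi'\qquad\text{for all }F\in U(C).
\end{equation}

We first determine $r$. There are $F,F'\in U(C)$ with $\dim F/(F\cap F')=2$. The relative position of $L_F$ and $L_{F'}$ is then the cocharacter $\lambda=(1,1,0,\dots,0,-1,-1)$ of $G$. By (\ref{eq:sandwich}) we have $t\,r(L_F)\subset r(L_{F'})$, so $\langle\chi,\lambda\rangle\leq1$ for every weight $\chi$ of $r$. The highest weights of the standard representation and of its dual pair to $1$ with $\lambda$. All other fundamental weights pair to $2$. Therefore
$$r\simeq\mathrm{std}^a\oplus(\mathrm{std}^\vee)^b\oplus\mathbf 1^c.$$

Next we determine $\Xi'$. As $F$ runs through $U(C)$, we have
$$\textstyle\sum L_F=\Xi=t^{-1}\bigcap L_F,\qquad\sum L_F^\vee=t^{-1}\Xi^\vee=t^{-1}\bigcap L_F^\vee.$$
Put $\Xi_*=\Xi^a\oplus(t^{-1}\Xi^\vee)^b$. Then (\ref{eq:sandwich}) gives
$$\Xi_*\oplus(B^+)^c\subset\Xi'\subset\Xi_*\oplus t^{-1}(B^+)^c.$$
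So $\Xi'=\Xi_*\oplus\Xi_0$, for a lattice $\Xi_0$ between $(B^+)^c$ and $t^{-1}(B^+)^c$. Let $x_0:\OO^c\hookrightarrow E_0$ be the modification defined by $\Xi_0$.

For $F\in U(C)$, the isomorphism $r(\VV)_F\otimes\OO_X\simeq\WW_F\otimes\OO_X$ now extends, by Beauville--Laszlo gluing, to an isomorphism
$$\iota:E^a\oplus(E^D)^b\oplus E_0\xrightarrow{\ \sim\ }E'.$$
Its completion at $\infty$ does not depend on $F$, so neither does $\iota$. The morphism $\F\to\F'$ attached to $(a,b,x_0,\iota)$ agrees with $\Psi$ on $U$, hence on the connected space $\F^a$.

Finally, choose $\gamma\in\GL_{n'}(\Qp)$ such that the morphism $\sigma$ of Definition~\ref{defi:modular} induces $f$ at one $C$-point of $M_\infty$. For $K_1\subset K$ small, $\sigma$ and $f$ induce two morphisms $M_{K_1}\to\M'_{K'}$. They lift the same morphism along the covering $\pi'$, and they agree at one point. As $M_{K_1}$ is connected, they are equal.
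\end{proof}

\begin{coro}\label{coro:main}
Assertions (1) and (2) of the introduction hold. Moreover, when $S=\M'_{K'}$:
\begin{enumerate}
\item[(3)] $f$ is equivariant for a homomorphism $J^1\to\Aut(E')$, where $J^1\subset J$ is the subgroup of elements of determinant $1$;
\item[(4)] in case {\rm(GL)}, if $\XX'$ has the same height as $\XX$, then $f$ is constant or is a finite \'etale covering of a connected component of $S$.
\end{enumerate}
\end{coro}

\begin{proof}
By \cite{SW}, Theorem B, the modification $x_0$ comes from a $p$-divisible group $H_0$, and isomorphic modifications give isogenous groups. This proves (1). If $a=b=0$ then $f$ is constant. Otherwise $E$ or $E^D$ is a direct summand of $E'$, which gives (2). For (3), let $J^1$ act naturally on $E$ and $E^D$ and trivially on $E_0$, and transport this action by $\iota$. In (4), a nonconstant $f$ has $a+b=1$ and $c=0$. Then $\sigma$ is the restriction of an isomorphism of towers, and $f$ is a change of level.
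\end{proof}

\subsection{Application to Shimura varieties}

Consider Siegel varieties with arbitrary level at $p$ and sufficiently small level away from $p$. Let $A$ and $A'$ be the universal abelian varieties in dimensions $g$ and $g'$. By the supersingular tube we mean the open subspace where the reduction is good and supersingular.

\begin{coro}
Let $g\geq3$. Let $f$ be an analytic morphism from a connected component of the supersingular tube in dimension $g$ to the supersingular tube in dimension $g'$. Then there are $a\geq0$ and $H_0$ such that $A'_{f(x)}[p^\infty]$ is isogenous to $A_x[p^\infty]^a\times H_0$ for every $C$-point $x$. If $g'<g$, then $f$ is constant.
\end{coro}

\begin{proof}
By the uniformization theorem (\cite{RZ}, Chap.~6), each tube is a finite disjoint union of quotients of a symplectic Rapoport--Zink space by discrete torsion-free groups. So the source is a quotient of some $M_K$ of type (Sp). Forgetting the polarization maps each piece of the target to some $S$, with discrete fibres. Apply Theorem~\ref{theo:main} to the composite, and note that $A_x[p^\infty]$ is self-dual.
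\end{proof}

\subsection{Perspectives}

Two questions remain open here. The first concerns small multiplicities. The bounds on $m$ and $g$ serve to find a Drinfeld curve with a nonzero complement $E_1$. We do not know whether the theorem holds for the simple groups $\XX$ of \cite{Fa}, other than Lubin--Tate groups and their duals.

The second concerns the fundamental group. Theorem~\ref{theo:liouville} holds for every $\Zp$-local system, whereas Sections~\ref{sec:drinfeld} and \ref{sec:rational} use the period morphism of the target. It is natural to ask whether, in large rank, every finite \'etale covering of $M_K$ is dominated by some $M_{K_1}$. This would be a local form of the congruence subgroup property.

\end{document}
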